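\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}^2}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Y}{\mathcal{Y}}

\begin{document}

\title[Stabilisation of families of $4$-manifolds]{Families of closed $4$-manifolds can require arbitrarily many stabilisations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A non-zero homology class of the smooth moduli space of a $4$-manifold is exotic if it vanishes in the topological moduli space. Konno and Lin found exotic classes for closed simply-connected $4$-manifolds which are killed by one stabilisation. Wall's stabilisation problem for families asks whether some fixed number of stabilisations kills every exotic class that is killed eventually. We show that the answer is no: every positive integer is the exact number of stabilisations needed to kill some exotic class of a closed simply-connected $4$-manifold. The classes come from bundles whose monodromy permutes the summands of a connected sum. They are detected by mod $2$ characteristic numbers of families instanton moduli spaces, on which stabilisation acts by the third Stiefel--Whitney class of the base point bundle.
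\end{abstract}

\maketitle

\section{Introduction}

Unless stated otherwise, all $4$-manifolds in this paper are closed, oriented, smooth and simply-connected. Write $\mathring X$ for the complement of an open disc in $X$. The {\em moduli space of $X$} is $\M(X) = B\mathrm{Diff}_\partial(\mathring X)$. Fibrewise connected sum with $S^2 \times S^2$ defines the {\em stabilisation map}
\[
s : H_k(\M(X)) \to H_k(\M(X \# S^2 \times S^2)).
\]
A non-zero class $\alpha$ is {\em exotic} if it maps to zero in the homology of $B\mathrm{Homeo}_\partial(\mathring X)$. Its {\em stabilisation number} is the least $n$ with $s^n \alpha = 0$, or $\infty$ if there is no such $n$.

In degree zero, the analogue of an exotic class is the difference $[X] - [X']$ of two homeomorphic, non-diffeomorphic $4$-manifolds. Wall proved that its stabilisation number is finite \cite{wall1}, and it is a well-known problem whether this number is always one \cite[Problem 4.7]{k3}. In each positive degree, Konno and Lin constructed exotic classes \cite{kl} and Konno constructed infinitely generated groups of them \cite{kon2}. All of these classes die after one stabilisation, as do the families of Auckly--Ruberman \cite{ar}. In the other direction, Lin showed that the Dehn twist on $K3 \# K3$ survives one stabilisation \cite{lin}. For manifolds with boundary, there are exotic pairs surviving one stabilisation \cite{kang} and exotic diffeomorphisms surviving two \cite{kpt}. Nicholson found stably diffeomorphic closed manifolds needing arbitrarily many stabilisations \cite{nic}, but they have infinite fundamental group and are not homotopy equivalent.

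Here we settle the families version of Wall's problem for closed simply-connected $4$-manifolds, by showing that the finite stabilisation numbers of exotic classes are unbounded.

\begin{theorem}\label{thm:main}
For every $n \ge 1$ there are a connected sum $X$ of copies of $\CP$ and $\CPb$, an integer $k < 96n$ and an exotic class $\alpha \in H_k(\M(X);\Z)$ of order two whose stabilisation number is exactly $n$.
\end{theorem}

Replacing $S^2 \times S^2$ by another manifold does not help. The following is contained in Theorem \ref{thm:homology}.

\begin{theorem}\label{thm:anyY}
For every $4$-manifold $Y$ there is an exotic class with finite stabilisation number which remains non-zero after fibrewise connected sum with $Y$.
\end{theorem}

In these examples the degree grows with $b_2(X)$. Our last result concerns bundles, and in it the base is fixed while the fibre may be as large as we like.

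\begin{theorem}\label{thm:bundles}
Let $N \ge 2$ be a power of two, let $m \ge 2$ and let $X$ be one of:
\begin{itemize}
\item[(1)] $((2m-1)N+1)\CP \# (10mN+1)\CPb$, or
\item[(2)] $((m-1)N+1)(S^2 \times S^2) \# mN\, K3$.
\end{itemize}
Then there are families $E_0, E_1$ with fibre $X$ over a closed manifold of dimension $2N-2$ such that:
\begin{itemize}
\item[(i)] $E_0$ and $E_1$ are isomorphic as topological bundles.
\item[(ii)] If $b_+(Y) \le N-2$, then $E_0 \# Y$ and $E_1 \# Y$ are not isomorphic as oriented smooth bundles.
\item[(iii)] $E_0 \# G \cong E_1 \# G$ smoothly, for a family $G$ with fibre $N(S^2 \times S^2)$. After $2N^2$ stabilisations, the classifying maps of $E_0$ and $E_1$ agree on mod $2$ homology.
\end{itemize}
\end{theorem}

The family $G$ is non-trivial, and we do not prove that $E_0$ and $E_1$ become isomorphic after ordinary stabilisations. Our methods say nothing about Wall's original problem in degree zero.

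The main ideas are as follows. In Donaldson's proof of his connected sum theorem \cite{don2}, a summand $S^2 \times S^2$ cuts down the instanton moduli space by the Euler class of the base point bundle $\E$. This class vanishes rationally. Mod $2$ it is $w_3(\E)$, and $w_3$ is not nilpotent in $H^*(BSO(3);\Z_2)$. Torsion classes of this kind were used for closed manifolds by Fintushel--Stern \cite{fs1} and Sasahira \cite{sas}, and indefinite summands have been studied in mod $2$ Floer theory by Daemi--Liu--Miller Eismeier \cite{dlm}. What we need is a family on whose moduli space a high power of $w_3(\E)$ is non-zero. We attach $N$ copies of a $4$-manifold to $S^4$ at a moving configuration of points. The moduli space is then built from gluing parameters, and a direct calculation gives $w_3(\E)^{N-1} \neq 0$.

Donaldson invariants of families go back to Ruberman \cite{rub1} and were made into characteristic classes by Konno \cite{kon1}. Our moduli spaces have positive dimension and need not be orientable, so we work with their mod $2$ fundamental classes; compare Baraglia's use of pin-cobordism classes in Seiberg--Witten theory \cite{bar}. To obtain classes on $\M(X)$ itself we sum over all $SO(3)$-bundles, as is done for spin$^c$-structures in \cite{rub2,kl}. To prevent cancellation, the sum is weighted by a topological characteristic class.

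\subsection{Structure of the paper}
Section \ref{sec:inv} defines the invariants and computes them for families which permute summands. Section \ref{sec:bundles} gives a criterion for stable triviality and proves Theorem \ref{thm:bundles}. Section \ref{sec:homology} constructs the weighted sum and proves Theorems \ref{thm:main} and \ref{thm:anyY}.

\section{Mod $2$ families Donaldson invariants}\label{sec:inv}

From now on (co)homology has $\Z_2$ coefficients unless others are shown, $e$ denotes the mod $2$ Euler class and $S = S^2 \times S^2$.

\subsection{Characteristic classes}

A {\em family} over a compact manifold $B$ is a smooth bundle $E \to B$ of oriented $4$-manifolds together with a trivial subbundle $B \times D^4 \subset E$, called the {\em base disc}. Families with fibre $X$ are classified by $\M(X)$. A {\em marking} of $E$ is a locally constant choice of non-zero class $v \in H^2(E_b)$, $b \in B$. Marked families are classified by a finite covering $\M^*(X) \to \M(X)$.

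Fix a marking $v$ and a fibrewise metric $g$. On each fibre there is at most one $SO(3)$-bundle with $w_2 = v$ and $p_1 = -\ell$. We call $\ell$ the {\em energy}. Let $M_\ell$ be the space of pairs $(b,[A])$, where $A$ is an instanton on this bundle over $E_b$. Its expected dimension is
\[
d = 2\ell - 3(1 + b_+(X)) + \dim B.
\]
There are no flat connections, since $v \neq 0$. Call $g$ {\em generic} if every $M_\ell$ is regular and contains no reducibles. If $\dim B < b_+(X)$, any $g$ can be made generic by a small perturbation. This is the generic metrics theorem \cite[\S 4.3]{dk}, with parameters as in \cite{rub1,kon1}. By unique continuation, the perturbation may be supported in any open set meeting every fibre.

An irreducible instanton on a simply-connected manifold has trivial stabiliser, and so does its restriction to any ball \cite[\S 4.3.4]{dk}. Hence there is a universal rank three bundle over $M_\ell \times_B E$. Its restriction to a point $x$ of the base disc is the {\em base point bundle} $\E_x \to M_\ell$. If $U$ is a ball around $x$, then $\E_x$ is pulled back from $B \times \mathcal{B}^*(U)$, where $\mathcal{B}^*(U)$ is the space of gauge equivalence classes of irreducible connections on $U$.

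Suppose that $B$ is closed of dimension $k \le b_+(X) - 2$ and that $d = 2p+3q$ with $p,q \ge 0$. Choose disjoint closed balls $U_1, \dots, U_{p+q}$ in the base disc. For $i \le p$ choose two sections of the base point bundle over $B \times \mathcal{B}^*(U_i)$, and let $Z_i$ be the locus where they are linearly dependent. For $i > p$ let $Z_i$ be the zero locus of one section. Then $Z_i$ is closed, has codimension $2$ or $3$, and represents $w_2$ or $w_3$ respectively. As in \cite[\S 9.2]{dk}, choose the sections so that all intersections of the $Z_i$ with the spaces $M_{\ell'}$, $\ell' \le \ell$, are transverse on each stratum.

\begin{lemma}\label{lem:class}
The set $M_\ell \cap Z_1 \cap \dots \cap Z_{p+q}$ is finite. There is a class $D^\ell_{p,q} \in H^k(\M^*(X))$ whose value on $(E,v)$ is the parity of this set. If $M_\ell$ is compact, this value is $\langle w_2(\E_x)^p w_3(\E_x)^q, [M_\ell] \rangle$.
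\end{lemma}
\begin{proof}
Suppose that a sequence in the intersection converges weakly to a point of $M_{\ell - 4j}$ with $j \ge 1$. At most $j$ of the balls contain a bubble point, so the limit satisfies all but at most $j$ of the conditions $Z_i$. It therefore lies in a transverse intersection of dimension at most $(d - 8j) - (d - 3j) = -5j$, which is impossible. So the intersection is finite.

Over a $(k+1)$-dimensional bordism generic metrics still exist, and the same count gives $1 - 5j < 0$. The parity is therefore independent of choices and defines a homomorphism on the unoriented bordism group $\mathfrak{N}_k(\M^*(X))$. The map $\mathfrak{N}_k \to H_k$ is onto, and its kernel is generated by products $B'' \times B' \to B' \to \M^*(X)$ with $\dim B'' > 0$ \cite{cf}. For such a product we may pull back all choices from $B'$, and then the intersection is empty. The last statement is clear.
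\end{proof}

Let $V$ be a $4$-manifold with $b_+(V) \ge 3$ odd and set $\ell_V = \frac{3}{2}(1 + b_+(V))$. For $v \neq 0$, let $\gamma_V(v) \in \Z_2$ be the number of instantons of energy $\ell_V$ with $w_2 = v$, for a generic metric on $V$. This is the mod $2$ reduction of the Donaldson invariant of degree zero. We use three known facts.
\begin{itemize}
\item[(D1)] For the elliptic surface $V = E(m)$, $m \ge 2$, we have $\gamma_V(v) = 1$ when $v$ is dual to a section plus $m$ times a fibre \cite{fri}.
\item[(D2)] If $V$ is a connected sum of two manifolds with $b_+ > 0$, then $\gamma_V = 0$ \cite{don2,mm}.
\item[(D3)] $\gamma_{V \# \CPb}(v)$ equals $\gamma_V(v|_V)$ if $v$ vanishes on $\CPb$, and is zero otherwise \cite[\S 9.3]{dk}, \cite{fs2}.
\end{itemize}

\subsection{Families which permute summands}

A {\em configuration} over $B$ is a finite covering $C \to B$ embedded fibrewise in $B \times \R^4$. Given a family $F \to C$, define a family $\#_C F \to B$ as follows. Its fibre over $b$ is obtained from $S^4 = \R^4 \cup \{\infty\}$ by taking the connected sum with $F_c$ at each point $c \in C_b$. We use the base discs of $F$ and the standard framing of $\R^4$, and place the new base disc at $\infty$. When $F = C \times V$ we write $\#_C V$. The connected sum $E \# E'$ of two families over $B$ is the case of two constant points.

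Let $P_C \to B$ be the bundle with fibres $\mathrm{Map}(C_b, SO(3))$. The group $SO(3)$ acts freely on it by right multiplication. Put
\[
\N_C = P_C/SO(3), \qquad \E = P_C \times_{SO(3)} \R^3 \to \N_C.
\]

For $N$ a power of two we define a configuration $C_N \to B_N$ of $N$ points in the open unit ball of $\R^3 \subset \R^4$, with centre of mass $0$. Let $B_1$ be a point and $C_1 = \{0\}$. Let
\[
B_{2N} = (S^2 \times B_N \times B_N)/\big( (z,b,b') \sim (-z,b',b) \big),
\]
and let the configuration over $[z,b,b']$ be
\[
\big( \tfrac12 z + \tfrac14 (C_N)_b \big) \cup \big( -\tfrac12 z + \tfrac14 (C_N)_{b'} \big).
\]
By induction $B_N$ and $C_N$ are closed connected manifolds of dimension $2N-2$. These are the classical cycles defining iterated Dyer--Lashof operations \cite{clm}.

\begin{lemma}\label{lem:number}
For $C = C_N$ we have $\langle w_2(\E)^{N-1} w_3(\E)^{N-1}, [\N_C] \rangle = 1$.
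\end{lemma}
\begin{proof}
Let $\rho \to B_N$ be the vector bundle with fibres $\mathrm{Map}(C_b,\R)$, and let $\bar\rho$ be its quotient by the constants. We first check the classical fact that
\begin{equation}\label{equ:euler}
\langle e(\bar\rho)^2, [B_N] \rangle = 1.
\end{equation}
The projection $pr : \R^3 \to \R^2$ of the configuration is a section $\sigma_N$ of $\bar\rho \oplus \bar\rho$. On $S^2 \times B_N \times B_N$, the section $\sigma_{2N}$ corresponds under a linear isomorphism to $(pr(z), \sigma_N(b), \sigma_N(b'))$. By induction each $\sigma_N$ has a single zero, which is transverse. This proves (\ref{equ:euler}).

Let $A \cong \Z_2^2$ be the group of diagonal matrices in $SO(3)$. Taking the first two columns, a point of $P_C/A$ is a pair of pointwise orthogonal functions $y_1, y_2 : C_b \to S^2$, each up to an overall sign. Consider
\[
\Pi = \mathbb{P}(\rho \otimes \R^3) \times_{B_N} \mathbb{P}(\rho \otimes \R^3),
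\]
with tautological line bundles $L_1, L_2$ and $a_i = w_1(L_i)$. Represent its points by pairs $(y_1,y_2)$ with $\sum_c |y_i(c)|^2 = N$. Then $P_C/A \subset \Pi$ is the transverse zero set of the section $(|y_1|^2, |y_2|^2, y_1 \cdot y_2)$ of
\[
\bar\rho \oplus \bar\rho \oplus (\rho \otimes L_1 \otimes L_2).
\]
On $P_C/A$ the bundle $\E$ splits as $L_1 \oplus L_2 \oplus (L_1 \otimes L_2)$, so that
\[
w_2(\E) w_3(\E) = (a_1^2 + a_1a_2 + a_2^2)\, a_1a_2(a_1+a_2) = a_1a_2(a_1^3 + a_2^3).
\]
The class $a_1^2a_2$ evaluates to $1$ on the fibres $SO(3)/A$ of $P_C/A \to \N_C$. So the required number is
\[
\big\langle (a_1a_2)^{N-1}(a_1^3+a_2^3)^{N-1}\, a_1^2a_2 \; e(\bar\rho)^2\, e(\rho \otimes L_1 \otimes L_2), [\Pi] \big\rangle.
\]
By (\ref{equ:euler}) it can be evaluated on one fibre $\mathbb{RP}^{3N-1} \times \mathbb{RP}^{3N-1}$ of $\Pi$, where $e(\rho \otimes L_1 \otimes L_2) = (a_1+a_2)^N$. Since $N$ is a power of two, we obtain the coefficient of $a_1^{2N-2}a_2^{2N-1}$ in
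\[
(a_1^3+a_2^3)^{N-1}(a_1+a_2)^N = (a_1^N + a_2^N) \sum_{i=0}^{N-1} a_1^{3i}a_2^{3(N-1-i)}.
\]
This counts the $i$ for which $3i = N-2$ or $3i = 2N-2$. As $N$ is not divisible by $3$, there is exactly one.
\end{proof}

\subsection{A gluing formula}

We use Donaldson's gluing theorem in the following form. See \cite[\S 4]{don1} and \cite[\S\S 7.2--7.3]{dk}, and \cite[\S IV]{don2} for its use with a trivial connection on one summand.

\begin{theorem}[Donaldson]\label{thm:don}
Let $V_1, \dots, V_N$ and $Y$ be Riemannian $4$-manifolds. Let $X_\lambda$ be obtained by joining each $V_i$ to $Y$ by a neck of size $\lambda$, at points near which the metrics are flat. Let $A_i$ be a regular irreducible instanton on $V_i$ whose moduli space has dimension zero, and let $\theta$ be the trivial connection on $Y$. Let $Gl \cong SO(3)^N$ be the set of identifications of the bundles at the joining points.

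For small $\lambda$ there are a smooth embedding $\Gamma$ of $Gl/SO(3)$ in the space of gauge equivalence classes of irreducible connections on $X_\lambda$, and a smooth section $h$ of $Gl \times_{SO(3)} (\R^3 \otimes H^+(Y))$, such that
\[
F^+_{\Gamma(y)} = \sigma(h(y)),
\]
where $\sigma$ is a fibrewise injective linear map. Every instanton on the glued bundle which is sufficiently close to $(A_1, \dots, A_N, \theta)$ away from the necks lies in the image of $\Gamma$.
\end{theorem}

We recall the construction, since we need to apply it fibrewise. One cuts off each $A_i$ in a radial gauge and joins the bundles to get an approximate solution $A'$. One splices the Green's operators for $d^+$ on the summands to get an operator $Q$, and takes $\sigma$ to be the product of a harmonic form with a cut-off function. Then $\Gamma = A' + Q\xi$, where $(\xi,h)$ is the unique small solution of $F^+_{A' + Q\xi} = \sigma(h)$, found by the contraction mapping principle. Once the cut-off functions are fixed no further choice is made. So $\Gamma$ and $h$ do not depend on the ordering of the $V_i$, and they vary smoothly with the metric on $Y$ and the joining points. The estimates are uniform when these data stay near a compact set.

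\begin{proposition}\label{prop:gluing}
Let $C$ be a configuration of $N$ points over a closed connected manifold $B$, and let $\Y \to B$ be a family with fibre $Y$. Let $b_+(V) \ge 3$ be odd and suppose that $\dim B < Nb_+(V) + b_+(Y)$. Let $v$ be a marking of $E = (\#_C V) \# \Y$ whose restrictions $v_c$, $c \in C_b$, to the copies of $V$ are all non-zero. Put $\ell = N\ell_V$. Then there is a generic metric for which $M_\ell$ is compact and the following holds.
\begin{itemize}
\item[(1)] If $v|_Y \neq 0$, then $M_\ell$ is empty.
\item[(2)] If $v|_Y = 0$, there is a map $\psi : M_\ell \to \N_C$ over $B$ with $\psi^*\E \cong \E_x$ and
\[
\psi_*[M_\ell] = \Big( \prod_{c \in C_b} \gamma_V(v_c) \Big)\, e(\E \otimes H^+(\Y)) \cap [\N_C].
\]
\end{itemize}
\end{proposition}
\begin{proof}
Regard $C$ as lying in the base disc of $\Y$, so that $E$ is obtained by attaching copies of $V$ to $\Y$ along $C$. Fix a metric on $V$ which is flat on the base disc and generic for every non-zero class. Then $V$ has no instantons with $w_2 \neq 0$ and energy less than $\ell_V$, and finitely many with energy $\ell_V$. Fix a fibrewise metric on $\Y$ which is Euclidean on the base disc, and form the connected sum with necks of size $\lambda$. Make the resulting metric generic by a perturbation supported in $\Y$ outside the base disc, which tends to zero with $\lambda$.

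Take a sequence of points of $M_{\ell'}$ with $\ell' \le \ell$ and $\lambda \to 0$. A subsequence converges weakly to instantons on the summands of some fibre \cite[\S 7.3]{dk}. Their Stiefel--Whitney classes are the restrictions of $v$, and their energies add up to at most $\ell'$. Each copy of $V$ carries energy at least $\ell_V$. Hence $\ell' = \ell$, no energy is lost, and the limit on $Y$ is flat. In particular it is trivial and $v|_Y = 0$.

It follows that for small $\lambda$ the spaces $M_{\ell'}$ with $\ell' < \ell$ are empty. So $M_\ell$ is compact, and (1) holds. If $v|_Y = 0$, it also follows that every point of $M_\ell$ is one of the instantons described by Theorem \ref{thm:don}.

Let $\widetilde\N$ be the union of the spaces $Gl/SO(3)$, over all $b \in B$ and all choices of an instanton of energy $\ell_V$ with $w_2 = v_c$ for each $c \in C_b$. Fix once and for all a frame at the joining point for each of the finitely many instantons on $V$. This exhibits $\widetilde\N$ as a covering of $\N_C$, whose degree is $\prod_c \gamma_V(v_c)$ mod $2$.

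Theorem \ref{thm:don}, applied fibrewise, gives an immersion $\Gamma$ of $\widetilde\N$ over $B$ and a section $h$ of $\E \otimes H^+(\Y)$ such that $\Gamma$ maps $h^{-1}(0)$ bijectively to $M_\ell$. At a zero of $h$, differentiating $F^+_\Gamma = \sigma(h)$ shows that $d\Gamma$ embeds $\ker dh$ in $TM_\ell$. The metric is generic, so
\[
\dim \ker dh \le \dim M_\ell = \dim B + 3(N-1) - 3b_+(Y) = \dim \widetilde\N - 3b_+(Y).
\]
Thus $h$ is transverse to zero, and $M_\ell$ is dual in $\widetilde\N$ to $e(\E \otimes H^+(\Y))$. Finally, the glued bundle is trivial over $Y$ and $SO(3)$ acts on it by constant gauge transformations. Hence $\Gamma^*\E_x \cong \E$, and we take $\psi$ to be the projection to $\N_C$.
\end{proof}

\begin{corollary}\label{cor:value}
Let $B$ be a closed connected manifold of any dimension with a map to $B_N$. Let $C$ be the pullback of $C_N$ and $\zeta$ the pullback of the generator of $H^{2N-2}(B_N)$. Let $V, \Y, E, v$ be as above, and suppose that $H^+(\Y)$ is trivial of rank $n \le N-1$. Then in $H^{2N-2}(B)$ we have
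\[
D^{N\ell_V}_{N-1,N-1-n}(E,v) = \begin{cases} \big( \prod_c \gamma_V(v_c) \big) \zeta & \text{if } v|_Y = 0, \\ 0 & \text{otherwise.} \end{cases}
\]
\end{corollary}
\begin{proof}
The class is defined and has degree $2N-2$, because $b_+ \ge 3N$ and
\[
2(N-1) + 3(N-1-n) = (2N-2) + 3(N-1) - 3n.
\]
Every mod $2$ homology class is represented by a manifold, so we may assume that $\dim B = 2N-2$. Since $e(\E \otimes H^+(\Y)) = w_3(\E)^n$, the result follows from Proposition \ref{prop:gluing} and Lemmas \ref{lem:class} and \ref{lem:number}.
\end{proof}

\section{Exotic bundles}\label{sec:bundles}

The configurations $C_N$ lie in $\R^3$. The spare fourth coordinate gives an upper bound on the number of stabilisations.

\begin{lemma}\label{lem:stable}
Let $C \subset B \times \R^3$ be a configuration of $N$ points over a closed connected manifold. Let $F, F' \to C$ be families with $F \# aS \cong F' \# aS$, and put $G = \#_C (aS)$. Then
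\[
(\#_C F) \# G \cong (\#_C F') \# G.
\]
If $j > \dim B$ is a power of two, the classifying maps of $\#_C F$ and $\#_C F'$ agree on mod $2$ homology after $aNj$ stabilisations.
\end{lemma}
\begin{proof}
The family $\#_C(F \# aS)$ is obtained by attaching $F$ along $C + \epsilon e_4$ and $aS$ along $C - \epsilon e_4$, for small $\epsilon > 0$. The points stay distinct as $\epsilon$ increases, and eventually the two configurations lie in disjoint fixed balls. So $\#_C(F \# aS) \cong (\#_C F) \# G$, which gives the first claim.

Connected sum makes $R = \bigoplus_X H_*(\M(X))$ a commutative ring, where $X$ runs over oriented diffeomorphism types. Stabilisation is multiplication by the generator $s$ of $H_0(\M(S))$. A family $E \to B$ defines an element
\[
[E] \in \mathrm{Hom}(H_*(B), R) = H^*(B) \otimes R,
\]
and $[E \# E'] = [E][E']$. We have $[G] = s^{aN} + \nu$ with $\nu \in H^{>0}(B) \otimes R$. Hence $[G]^j = s^{aNj} + \nu^j = s^{aNj}$. By the first claim, this annihilates $[\#_C F] - [\#_C F']$.
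\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bundles}]
In case (1) take
\[
V = E(m) \# \CPb, \qquad V' = (2m-1)\CP \# 10m\CPb.
\]
In case (2) take $V = E(2m)$ and $V' = (m-1)S \# mK3$. In both cases $\mathring V$ and $\mathring V'$ are homeomorphic relative to the boundary \cite{fq}, and $V \# S \cong V' \# S$ smoothly \cite{moi,gom}. By (D1)--(D3), $\gamma_V(v_0) = 1$ for some $v_0 \neq 0$, while $\gamma_{V'} = 0$. Let $C = C_N$ and
\[
E_0 = (\#_C V) \# S, \qquad E_1 = (\#_C V') \# S.
\]
Both have fibre $X$. Part (i) is immediate, and (iii) is Lemma \ref{lem:stable} with $a = 1$ and $j = 2N$.

For (ii), put $n = b_+(Y) + 1 \le N-1$ and $D = D^{N\ell_V}_{N-1,N-1-n}$. Give $E_0 \# Y$ the marking $v$ which is $v_0$ on each copy of $V$ and zero on $S \# Y$. By Corollary \ref{cor:value}, $D(E_0 \# Y, v) \neq 0$.

Suppose that $E_0 \# Y \cong E_1 \# Y$, and let $v'$ correspond to $v$. The monodromy permutes the $N$ summands transitively and $N$ is even, so $v$ vanishes on every monodromy invariant integral homology class. The same is then true of $v'$. Hence $v'$ vanishes on $S \# Y$. Being invariant and non-zero, it is non-zero on every copy of $V'$. Proposition \ref{prop:gluing} now gives a generic metric on $E_1 \# Y$ for which $M_\ell$ is compact and $\psi_*[M_\ell] = 0$.

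The isomorphism need not preserve base discs. It gives a second base disc in $E_1 \# Y$, and so a second base point bundle $\E_{x'}$. There is a class on $E_1 \# Y$ restricting to $v'$ on the fibres. It differs from $w_2$ of the universal bundle on $M_\ell \times_{B_N} (E_1 \# Y)$ by a class pulled back from $M_\ell$. Therefore $w_2(\E_{x'}) - w_2(\E_x)$ is pulled back from $B_N$. It follows that $w_2(\E_{x'})$ and $w_3(\E_{x'}) = Sq^1 w_2(\E_{x'})$ are pulled back under $\psi$. All their characteristic numbers on $M_\ell$ vanish, which contradicts $D(E_0 \# Y, v) \neq 0$.
\end{proof}

\begin{remark}
By \cite[Theorem 2]{wall2}, the diffeomorphism $V \# S \cong V' \# S$ can be chosen to agree on homology with the homeomorphism. The proof of Lemma \ref{lem:stable} then applies with markings. So $E_0$ and $E_1$ differ by an exotic class in $H_{2N-2}(\M^*(X))$ whose stabilisation number lies between $N-1$ and $2N^2$. The degree does not depend on $m$. In even dimensions at least six, by contrast, stabilisation is injective in a fixed degree once the genus is large \cite{grw}.
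\end{remark}

\section{Exotic homology classes}\label{sec:homology}

To pass from $\M^*(X)$ to $\M(X)$ we apply the transfer, which sums over markings. For $K3$ there is an even number of markings with $\gamma = 1$, so the plain sum is of no use. We will weight it by a class which selects an odd number of them.

Let $K = K(\Z_2,2)$. Let $E \to B$ be a family and $v$ a locally constant class in $H^2(E_b)$, which for the moment may be zero. By the Serre spectral sequence, $v$ extends uniquely to a class $\tilde v \in H^2(E, B \times D^4)$. Composing with the Becker--Gottlieb transfer $\tau_E$ \cite{bg} gives a stable map
\[
\phi(E,v) = \tilde v \circ \tau_E : B_+ \to E_+ \to K.
\]
The transfer is natural under pullback and compatible with composition with a finite covering. It is additive: if $E$ is a union of bundles $E'$ and $E''$ along their common boundary $\partial$, then $\tau_E = \tau_{E'} + \tau_{E''} - \tau_\partial$ \cite{bs}. For a disc bundle it is the zero section, and for an oriented circle bundle it is zero. Since $\tilde v$ vanishes on the punctured $4$-spheres used to form connected sums, we get
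\begin{equation}\label{equ:phi}
\phi(\#_C F, v) = \phi(F,v) \circ \tau_C, \qquad \phi(E \# E', v) = \phi(E,v) + \phi(E',v).
\end{equation}
For a product family $\phi = 0$, as $K$ is connected.

\begin{lemma}\label{lem:kappa}
For each $m \ge 1$ there is a class $\kappa_m \in H^{2m}(\M^*(X))$ with the following property. Suppose that $\phi(E,v) = w_2(L) \circ \tau_\Lambda$, where $\pi : \Lambda \to B$ is an $m$-sheeted covering and $L \to \Lambda$ is a complex line bundle. Then $\kappa_m(E,v) = e(\pi_* L)$, where $(\pi_*L)_b$ is the sum of the fibres of $L$ over $\Lambda_b$.
\end{lemma}
\begin{proof}
Regard $\phi$ as a map $B \to \Omega^\infty\Sigma^\infty K$. The target has a filtration $\mathcal{F}_m$ by the number of particles, with
\[
\mathcal{F}_m/\mathcal{F}_{m-1} = (E\Sigma_m)_+ \wedge_{\Sigma_m} K^{\wedge m}.
\]
The filtration splits stably \cite{sna}. So the $m$-th external Steenrod power of the fundamental class of $K$, pulled back to $\mathcal{F}_m$, extends to a class $\kappa \in H^{2m}(\Omega^\infty\Sigma^\infty K)$. Put $\kappa_m(E,v) = \phi^*\kappa$, which is natural under pullback.

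The map $w_2(L) \circ \tau_\Lambda$ is the composite $B \to E\Sigma_m \times_{\Sigma_m} K^m \to \mathcal{F}_m$ determined by $\Lambda$ and $w_2(L)$ \cite{kp}. The Thom class of $\pi_*L$ is the Steenrod power of the Thom class of $L$, and restricting to the zero section gives the result.
\end{proof}

Next we build a family for which $\phi$ records the values of $v$ on chosen homology classes.

\begin{lemma}\label{lem:block}
For some $r$ with $1 \le r \le 23$ there are closed connected oriented surfaces $\Sigma_1, \dots, \Sigma_r$ and families $F, F'$ over $T = \Sigma_1 \times \dots \times \Sigma_r$, with fibres
\[
V = K3 \# (r+1)\CPb, \qquad V' = 3\CP \# (r+20)\CPb
\]
and trivial monodromy on homology, such that:
\begin{itemize}
\item[(1)] $F$ and $F'$ are topologically isomorphic, and $F \# aS \cong F' \# aS$ smoothly for some $a$.
\item[(2)] There are classes $\xi_1, \dots, \xi_r \in H_2(V)$ such that $\phi(F,v)$ is the sum of the stable maps $\langle v, \xi_i \rangle u_i : T_+ \to K$. Here $u_i$ is the pullback of the generator of $H^2(\Sigma_i)$. The same holds for $F'$.
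\item[(3)] If $\Omega = \{ v : \langle v, \xi_i \rangle = 1 \text{ for all } i \}$, then $\sum_{v \in \Omega} \gamma_V(v) = 1$.
\end{itemize}
\end{lemma}
\begin{proof}
The manifolds $W = K3 \# \CPb$ and $W' = 3\CP \# 20\CPb$ are $h$-cobordant \cite{wall1}. By the cork theorem \cite{cfhs,mat}, we can write $W = W_0 \cup J$ and $W' = W_0 \cup J'$, where $J, J'$ are compact, contractible and $h$-cobordant relative to the boundary. Relative to the boundary, $J$ and $J'$ are homeomorphic \cite{fq} and $J \# aS \cong J' \# aS$ smoothly for some $a$ \cite{qui}.

Choose an orthogonal basis of $H_2(W_0;\Z) = H_2(W;\Z)$ consisting of classes of square $\pm 1$. After tubing away intersection points, it is represented by disjoint connected surfaces $\Sigma_1, \dots, \Sigma_{23}$ in the interior of $W_0$. Place the base disc in $W_0$, away from them. Define the support of $v \in H^2(W)$ to be $\{ i : \langle v, \Sigma_i \rangle = 1 \}$. By (D1) and (D3) there are non-zero classes with $\gamma_W = 1$. Choose one whose support is maximal under inclusion, and number the surfaces so that this support is $\{1, \dots, r\}$. A class is determined by its support, so
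\begin{equation}\label{equ:odd}
\sum_{\mathrm{supp}(v) \supseteq \{1, \dots, r\}} \gamma_W(v) = 1.
\end{equation}

Along $\Sigma_i$ the tangent bundle of $W$ is a sum $T\Sigma_i \oplus \nu_i$ of complex line bundles. Using this complex structure and the exponential map, let $F_t$ be the blowup of $W$ at the points $t_1, \dots, t_r$, where $t = (t_1, \dots, t_r) \in T$. Define $F'$ from $W'$ in the same way. The two families differ only in replacing $T \times J$ by $T \times J'$. The summands $S$ can be moved from $J$ to the base disc along an arc missing the surfaces, so (1) follows.

Write $v = v_0 + \sum \epsilon_i e_i$, where $v_0 \in H^2(W)$ and the $e_i$ are the exceptional classes. Then $\tilde v$ is the pullback of $v_0$ plus the duals of the exceptional divisors $\mathcal{E}_i = \mathbb{P}(T\Sigma_i \oplus \nu_i)$ for which $\epsilon_i = 1$. Compare $F$ with $T \times W$, for which $\phi = 0$. Additivity gives
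\[
\phi(F,v) = \sum_{i=1}^r \big( \tilde v \circ \tau_{\mathcal{E}_i} - \langle v_0, \Sigma_i \rangle u_i \big).
\]
The sphere bundle $\mathcal{E}_i$ is a union of two disc bundles. Its transfer is therefore the sum of the sections $\mathbb{P}(T\Sigma_i)$ and $\mathbb{P}(\nu_i)$. On these the normal bundle of $\mathcal{E}_i$ restricts to $T\Sigma_i$ and $\nu_i$, which have even and odd degree respectively. So $\tilde v$ restricts to $\langle v_0, \Sigma_i \rangle u_i$ on the first section and to $(\langle v_0, \Sigma_i \rangle + \epsilon_i) u_i$ on the second. This proves (2), with $\xi_i$ the sum of $[\Sigma_i]$ and the $i$-th exceptional sphere.

By (D3), only classes with all $\epsilon_i = 0$ contribute to the sum in (3). That sum is therefore (\ref{equ:odd}).
\end{proof}

\begin{theorem}\label{thm:homology}
Let $r$ be as in Lemma \ref{lem:block}, let $N \ge 2$ be a power of two, and put
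\[
X = (3N+1)\CP \# ((r+20)N+3)\CPb, \qquad k = 2(r+1)N - 1.
\]
There is an exotic class $\alpha \in H_k(\M(X);\Z)$ of order two with finite stabilisation number, whose image in $H_k(\M(X \# Y);\Z)$ is non-zero whenever $b_+(Y) \le N-2$.
\end{theorem}
\begin{proof}
Let $B' \to B_N$ be the bundle with fibres $\mathrm{Map}((C_N)_b, T)$ and put $B = B' \times \mathbb{RP}^2$. This is a closed connected manifold of dimension $k+1$. Let $C \to B$ be the pullback of $C_N$, and pull back $F, F'$ along the evaluation map $C \to T$. Let $G$ be the pullback to $B$ of the family $\#_{C_2} \CPb$ over $B_2 = \mathbb{RP}^2$. Set
\[
E = (\#_C F) \# G \# S, \qquad E' = (\#_C F') \# G \# S.
\]
Since $V \# S \cong V' \# S$ \cite{moi}, both families have fibre $X$. Let $f, f' : B \to \M(X)$ classify them and define
\[
\alpha = \beta( f_*[B] - f'_*[B] ),
\]
where $\beta$ is the Bockstein from mod $2$ to integral homology. The factor $\mathbb{RP}^2$ is there only to produce an integral class. Clearly $2\alpha = 0$. By Lemma \ref{lem:block}(1), $\alpha$ vanishes in the topological moduli space. By Lemma \ref{lem:stable}, it has finite stabilisation number.

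Now let $n = b_+(Y) + 1 \le N-1$ and put $D = D^{6N}_{N-1,N-1-n}$. Define
\[
\Theta = tr( \kappa_{rN} \cup D ) \in H^{2rN + 2N-2}(\M(X \# Y)),
\]
where $tr$ is the transfer of the covering $\M^*(X \# Y) \to \M(X \# Y)$. We claim that
\begin{equation}\label{equ:theta}
\Theta(E \# Y) = \zeta', \qquad \Theta(E' \# Y) = 0,
\end{equation}
where $\zeta'$ is the pullback to $B$ of the top class of $B'$.

Let $\widehat B \to B$ be the covering by all markings of $E \# Y$. Choose on each $\Sigma_i$ a complex line bundle $L_i$ with a section that has a single transverse zero $t_i^0$. Let $\pi : \Lambda \to \widehat B$ be the pullback of $C \times \{1, \dots, r\}$. Define $L \to \Lambda$ at $(c,i)$ to be the pullback of $L_i$ if $\langle v_c, \xi_i \rangle = 1$, and the trivial line otherwise. By (\ref{equ:phi}), the summands $G$, $S$ and $Y$ contribute nothing to $\phi$. So Lemma \ref{lem:block}(2) gives $\phi = w_2(L) \circ \tau_\Lambda$, and Lemma \ref{lem:kappa} gives $\kappa_{rN} = e(\pi_*L)$.

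The sections of the $L_i$, together with the section $1$ of the trivial line, define a transverse section of $\pi_*L$. To describe its zero set, let
\[
\iota : B_0 = B_N \times \mathbb{RP}^2 \to B
\]
be the inclusion of the locus where the map to $T$ is constant at $t^0 = (t_1^0, \dots, t_r^0)$. The zero set is the covering $\widehat B_0 \to B_0$ formed by the markings with $v_c \in \Omega$ for all $c$. Hence
\[
\Theta(E \# Y) = \iota_!\, tr_{\widehat B_0/B_0}(D).
\]
Over $B_0$ the family is $(\#_C V) \# \Y$ with $\Y = G \# S \# Y$. Here $H^+(\Y)$ is trivial of rank $n$, because $G$ has negative definite fibres. Also $0 \notin \Omega$ and $\ell_V = 6$. So Corollary \ref{cor:value} applies to each component of $\widehat B_0$, and with Lemma \ref{lem:block}(3) it gives
\[
tr_{\widehat B_0/B_0}(D) = \Big( \sum_{v \in \Omega} \gamma_V(v) \Big)^N \zeta = \zeta.
\]
Since $\iota_!\zeta = \zeta'$, the first equality in (\ref{equ:theta}) follows. The same calculation applies to $E'$, where $\gamma_{V'} = 0$ by (D2). This proves the claim.

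Let $\omega \in H^1(\M(X \# Y))$ be $w_1$ of the flat bundle with fibre $H^2(X \# Y;\R)$. The monodromy of $G$ swaps two exceptional classes. So $\omega(E \# Y)$ is the generator $\mu$ of $H^1(\mathbb{RP}^2)$ plus a class from $B'$, and $(\Theta \cup \omega)(E \# Y) = \zeta'\mu$. Writing $\alpha_Y$ for the image of $\alpha$, we conclude from (\ref{equ:theta}) that
\[
\langle \Theta \cup \omega, \alpha_Y \rangle = \langle Sq^1(\zeta'\mu), [B] \rangle = \langle \zeta'\mu^2, [B] \rangle = 1.
\]
Thus $\alpha_Y \neq 0$. Taking $Y = S^4$ shows that $\alpha \neq 0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:anyY}]
Theorem \ref{thm:anyY} follows by taking $N \ge b_+(Y) + 2$. For Theorem \ref{thm:main}, choose a power of two with $n+1 \le N \le 2n$. The class $\alpha$ of Theorem \ref{thm:homology} has degree $k < 48N \le 96n$. Its stabilisation number $n'$ is finite, and $n' \ge N-1 \ge n$. So $s^{n'-n}\alpha$ is exotic, has order two and has stabilisation number exactly $n$. The underlying manifold $X \# (n'-n)S$ is again a connected sum of copies of $\CP$ and $\CPb$.
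\end{proof}

\end{document}
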